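\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\Om}{\Omega}
\newcommand{\OO}{\mathcal O}
\newcommand{\GG}{\mathcal G}
\newcommand{\TT}{\mathcal T}
\newcommand{\RR}{\mathbb R}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\head}[1]{\smallskip\noindent{\bfseries\sffamily #1}\ }

\begin{document}

\title{Rank one chaos in the Kuramoto model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $N\ge4$ and every positive coupling strength, the classical Kuramoto model of $N$ oscillators has a strange attractor with an SRB measure for a set of natural frequencies of positive Lebesgue measure. For $N\le3$ this is impossible. We find a dissipative homoclinic loop in the averaged motion of two widely detuned pairs of oscillators, bound from below the exponentially small forcing that averaging leaves behind, and amplify this forcing by the mechanism of Wang and Ott.
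\end{abstract}

\maketitle

\section{Introduction}

This paper links the theory of rank one maps to the standard model of synchronization,
\begin{equation}\label{kur}
\dot\theta_i=\omega_i+\frac KN\sum_{j=1}^N\sin(\theta_j-\theta_i),\qquad i=1,\dots,N.
\end{equation}
We determine the values of $N$ for which \eqref{kur} can have observable chaos: they are exactly the integers $N\ge4$.

\head{A. Chaos in the Kuramoto model.}
Equation \eqref{kur} was introduced in \cite{Ku}; see \cite{St,DB} for surveys. For finite $N$ the rigorous theory is mainly concerned with phase locking. When the frequencies are equal the flow is a gradient flow, and its global structure has recently been described in \cite{BMPRS}.

When the frequencies are spread out, simulations show much more complicated behavior. In 2005, Maistrenko, Popovych and Tass \cite{MPT,PMT} observed chaotic attractors for $N\ge4$. Later numerical studies include \cite{CGP,SG}. To our knowledge there has been no proof of chaos in \eqref{kur} for any $N$, even in the weak sense of a horseshoe.

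The difficulty is that the model offers little to adjust. The network and the coupling function are fixed. The vector field is locally a gradient, so its equilibria have real, semisimple spectrum, and saddle-foci and nilpotent singularities do not occur.

\head{B. Forced homoclinic loops.}
Consider a planar flow with a homoclinic loop to a saddle with eigenvalues $\beta>0$ and $-n\beta$, where $n>1$. An orbit that arrives at distance $g>0$ from the stable manifold stays near the saddle for a time of about $\beta^{-1}\ln g^{-1}$. It leaves at a distance of about $g^n$ from the unstable manifold. Suppose that a forcing of frequency $\Om$ and phase $\theta$ makes $g\approx\rho-\mu\sin\theta$. One turn around the loop is then close to the circle map
\begin{equation}\label{idea}
\theta\mapsto\theta+\mathrm{const}-\frac\Om\beta\ln(\rho-\mu\sin\theta).
\end{equation}
Building on Afraimovich and Shil'nikov \cite{AS}, Wang and Ott \cite{WO} justified this approximation in $C^3$. They obtained SRB measures from the rank one theory of Wang and Young \cite{WY1,WY2,WY3}, which descends from \cite{BC}.

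The feature of \eqref{idea} that we exploit is that, up to a rotation, it depends on $\mu$ only through $\mu/\rho$. The forcing may therefore be exponentially small, provided that we know its shape.

\head{C. Outline of the argument.}
Equation \eqref{kur} comes with neither a loop nor a forcing, and we have to find both. We group the oscillators into four clusters and the clusters into two pairs. The pairs rotate against each other with a large frequency $\Om$. Each pair is tuned to the threshold of locking, so that its phase difference rests near $\pi/2$ and occasionally \emph{slips} by $2\pi$.

After averaging, a slip of one pair gives the other a push of order $\Om^{-2}$. For $N\ge5$ the two pushes are unequal, and this creates a dissipative loop. For $N=4$ they are equal, and the loop is created by a term of order $\Om^{-4}$, which we compute. The fast rotation acts on the loop as a periodic forcing that is smaller than every power of $\Om^{-1}$. By following a slip into complex time we show that this forcing is asymptotic to a nonzero sinusoid. The passage near the saddle then amplifies it as in \eqref{idea}.

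The main theorem is stated in Section~\ref{s2}. Section~\ref{s3} treats a solvable model and recalls the rank one theorem. The proof occupies Sections~\ref{s4}--\ref{s7}, and it uses no numerical computation.

\head{D. Credits.}
Besides the mechanism of \cite{WO}, we use several known ideas. The reduction of weakly coupled oscillators near threshold to pulse-coupled Riccati equations is familiar in neuroscience \cite{EK,HI}, and the corresponding flows on the two-torus are studied in \cite{BM}. Exponential averaging is due to Neishtadt \cite{Ne}. Recovering an exponentially small Fourier coefficient from a complex singularity is the method of Lazutkin and his school \cite{GL}. The symmetric invariant torus of Section~\ref{s72} appears in \cite{PMT,CP}, and the role of four clusters is discussed in \cite{SG}.

\section{Statement of results}\label{s2}

Equation \eqref{kur} commutes with a common rotation of all phases. It therefore induces a flow on the torus $\mathbb T^{N-1}$ of phase differences, which we call the \emph{reduced flow}.

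An invariant probability measure is an \emph{SRB measure} if it has a positive Lyapunov exponent almost everywhere and absolutely continuous conditional measures on unstable manifolds. A point is \emph{generic} for a measure if the forward time average of every continuous function along its orbit equals the integral of that function.

\begin{theorem}\label{main}
Let $N\ge4$ and $K>0$. There is a set $\Delta\subset\RR^N$ of positive Lebesgue measure such that the following hold for every $(\omega_1,\dots,\omega_N)\in\Delta$.
\begin{enumerate}
\item The reduced flow has a compact attractor that carries an ergodic SRB measure $m$. One Lyapunov exponent of $m$ is positive, one is zero, and the others are negative.
\item Lebesgue almost every point of an open neighborhood of the attractor is generic for $m$.
\end{enumerate}
\end{theorem}

\begin{remark}
The bound on $N$ is sharp. For $N\le3$ the reduced phase space has dimension at most two, so the flow has zero entropy \cite{Yo} and no SRB measure.
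\end{remark}

\begin{remark}
If the frequencies are drawn independently from a Gaussian or a Cauchy law, then the conclusions hold with positive probability for every $N\ge4$ and $K>0$. The set that we construct is very thin, however. We make no claim about the particular frequencies used in \cite{MPT,PMT}, and our attractors are not global.
\end{remark}

\section{A model with instantaneous slips}\label{s3}

\subsection{The homoclinic loop}\label{s31}
Fix $k_1\ge k_2>0$ and an irrational number $n>k_1/k_2$. For $s>0$ consider
\begin{equation}\label{model}
X'=X^2-s^2,\qquad Y'=Y^2-n^2s^2,
\end{equation}
with the following rule. When $X$ reaches $+\infty$, it restarts at $-\infty$ and $Y$ jumps by $k_1$. When $Y$ reaches $+\infty$, it restarts at $-\infty$ and $X$ jumps by $k_2$.

The saddle $(s,-ns)$ has eigenvalues $2s$ and $-2ns$. Its local unstable and stable manifolds lie in $\{Y=-ns\}$ and $\{X=s\}$. Let $2ns<k_1$, and take an orbit that reaches $X=+\infty$ with $Y=-ns+z$, where $z$ is small. After the jump, $Y$ blows up in a finite time $T$, and $\partial_zT<0$. Just after the second jump, $X-s$ equals
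\begin{equation}\label{G0}
\GG_0(s,z)=k_2-s-s\coth(sT).
\end{equation}
For $z=0$ put $v=e^{-2sT}$. Then $v^n=1-2ns/k_1$, and
\[
\GG_0(s,0)=k_2-k_1\frac{1-v^n}{n(1-v)}=k_2-k_1\int_0^1\bigl(v+t(1-v)\bigr)^{n-1}dt .
\]
The integral has positive derivative in $v$ and runs from $1/n$ to $1$. Thus, if $k_1>k_2$, there is $s_0\in(0,k_1/2n)$ such that
\begin{equation}\label{trans}
\GG_0(s_0,0)=0,\qquad \partial_s\GG_0(s_0,0)\ne0,\qquad \partial_z\GG_0(s_0,0)\neq0 .
\end{equation}
This is a dissipative homoclinic loop, unfolded by $s$. If $k_1=k_2$ there is no such $s_0$, which is why the case $N=4$ needs a finer analysis.

\subsection{Rank one maps}
Let $\Sigma=[-1,1]\times\mathbb S^1$, with coordinates $(\mathsf X,\theta)$. We need the following case of the Wang--Young theory \cite{WY1,WY2,WY3}.

\begin{proposition}\label{WY}
Fix a sufficiently large $L$. Let $F_{a,j}:\Sigma\to\Sigma$, where $a\in[0,2\pi]$ and $j\in\mathbb N$, be embeddings with the following properties.
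\begin{itemize}
\item[(R1)] As $j\to\infty$, $F_{a,j}(\mathsf X,\theta)$ converges to $(0,\ \theta+a+L(\mathsf X+\sin\theta))$ in $C^3$, as a function of $(a,\mathsf X,\theta)$.
\item[(R2)] The ratio of the values of $|\det DF_{a,j}|$ at any two points of $\Sigma$ is bounded independently of $a$ and $j$.
\end{itemize}
Then for every large $j$ there is a set of values of $a$ of positive measure for which $F_{a,j}$ has an ergodic SRB measure and Lebesgue almost every point of $\Sigma$ is generic for it.
\end{proposition}

This is the combination of Propositions 3.1--3.3 of \cite{WO} for $\Psi=\sin$. The admissibility of the limiting circle family and the lower bound on its expansion rate, both required there, hold for large $L$.

\section{Standard forms}\label{s4}

\subsection{Four clusters}
Rescaling time multiplies $K$ and all $\omega_i$ by one factor, so we may take $K/N=1/2$. Until Section~\ref{s62}, the oscillators $5,\dots,N$ have the same frequency and phase as oscillator $3$. On this invariant set,
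\begin{equation}\label{four}
\dot\theta_j=\omega_j+\sum_{k=1}^4w_k\sin(\theta_k-\theta_j),\qquad
w_1=w_2=w_4=\tfrac12,\quad w_3=\tfrac{N-3}2 .
\end{equation}
The pairs $\{1,2\}$ and $\{3,4\}$ have weights $M_1=1$ and $M_2=M=(N-2)/2$. We use the coordinates
\[
\phi_1=\theta_1-\theta_2,\quad \phi_2=\theta_3-\theta_4,\quad
\vp=\frac{w_3\theta_3+w_4\theta_4}{M}-\frac{\theta_1+\theta_2}2 ,
\]
and denote the same combinations of the frequencies by $\nu_1$, $\nu_2$ and $\Om$. The angle $\vp$ is taken modulo $2\pi$. Adding $2\pi$ to $\phi_j$ amounts to a constant shift of $\vp$.

For $N=4$, put $p=(\phi_1+\phi_2)/2$ and $q=(\phi_1-\phi_2)/2$. Then \eqref{four} reads
\begin{equation}\label{sym}
\begin{aligned}
\dot p&=\tfrac12(\nu_1+\nu_2)-\sin p\,(\cos q+\cos\vp),\\
\dot q&=\tfrac12(\nu_1-\nu_2)-\sin q\,(\cos p+\cos\vp),\\
\dot\vp&=\Om-\sin\vp\,(\cos p+\cos q).
\end{aligned}
\end{equation}
This system is invariant under $(\vp,\Om)\mapsto(-\vp,-\Om)$ and under the \emph{exchange} of $(\phi_1,\nu_1)$ with $(\phi_2,\nu_2)$.

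\head{Scales.}
We put $\ve=\Om^{-1}$, $\mu_0=e^{-\Om/M}$, and
\[
(\delta,\sigma)=(\ve,\ \ve^2)\ \text{ if }N\ge5,\qquad
(\delta,\sigma)=(\ve^2,\ \ve^4\ln\Om)\ \text{ if }N=4 .
\]
In both cases $\ve^2\delta=o(\sigma)$. We also put
\begin{equation}\label{kicks}
k_1=\frac{\pi M_2^2w_1w_2}{M_1},\qquad k_2=\frac{\pi M_1^2w_3w_4}{M_2}.
\end{equation}
The ratio $k_1/k_2=M^3/(2M-1)$ equals $1$ for $N=4$ and exceeds $1$ for $N\ge5$. We fix an irrational $n>k_1/k_2$ and the constant $L$ of Proposition~\ref{WY}. We then fix a small radius $r>0$, and finally let $\Om\to\infty$.

\head{Notation.}
Constants may depend on $r$ unless we say otherwise. We write $\OO(u)$ for a function whose $C^3$ norm, in the phase variables and all parameters other than $\Om$, is at most $\ve^{-C}u$ for some constant $C$. From now on $t=\ve\vp$, up to an additive constant, serves as time. A prime denotes $d/dt$, and a dot still refers to the original time.

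\subsection{The averaged equations}

\begin{lemma}\label{avg}
Restrict $(\phi_1,\phi_2,\nu_1,\nu_2)$ to a bounded complex set, and let $|\Im\vp|\le2$. There is a real-analytic change of $(\phi_1,\phi_2)$ of the form $\mathrm{id}+\ve Z+O(\ve^2)$, periodic in $\vp$ and with $Z$ of zero mean in $\vp$, after which $\phi_j'=V_j(\phi_1,\phi_2)+O(\ve^9)$. Here
\begin{equation}\label{V}
V_1=\bigl(1+O(\ve^2)\bigr)f_1(\phi_1)+\ve^2M_1w_3w_4\sin\phi_1\cos^2\phi_2+O(\ve^2\delta),
\end{equation}
and $f_1=\nu_1-M_1\sin\phi_1+O(\delta)$ does not depend on $\phi_2$. The same formula with the pairs interchanged gives $V_2$. For $N=4$ the change commutes with the exchange.
\end{lemma}

The proof is in Section~\ref{s71}.

\subsection{A standard form near the double threshold}
Near the point $\phi_1=\phi_2=\pi/2$ the averaged field is small, so we can average much further there.

\begin{proposition}\label{local}
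There are coordinates $(x,y)$ on a complex polydisc $U=\{|x|,|y|<2r\}$, and parameters $(\lambda_1,\lambda_2)$ replacing $(\nu_1,\nu_2)$, with the following properties. For $|\lambda_j|\le\ve^2\delta$ we have $\nu_j=M_j+O(\delta)$. In $U$ the vector field is the sum of a holomorphic remainder $O(e^{-c\Om/r})$, where $c>0$ is independent of $r$, and an autonomous field
\begin{equation}\label{nf}
\begin{aligned}
x'&=\lambda_1+x^2+\gamma_1y+\kappa_1xy+O(\delta|x|R^2+\ve^2\delta|y|^2),\\
y'&=\lambda_2+y^2+\gamma_2x+\kappa_2xy+O(\delta|y|R^2+\ve^2\delta|x|^2).
\end{aligned}
\end{equation}
Here $R=|x|+|y|$, $\gamma_j=O(\ve^2\delta)$ and $\kappa_j=O(\ve^2)$.
\end{proposition}

\begin{proof}
In the coordinates of Lemma~\ref{avg}, put
\[
x=M_1\tan\bigl(\tfrac12\phi_1-\tfrac\pi4\bigr),\qquad y=M_2\tan\bigl(\tfrac12\phi_2-\tfrac\pi4\bigr).
\]
The equation $\phi_1'=M_1(1-\sin\phi_1)$ becomes $x'=x^2$, and likewise for $y$. For $|x|,|y|\le4r$, $|\nu_j-M_j|\le r^2$ and small $\ve$, the field is bounded by $Cr^2$ with $C$ independent of $r$.

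We apply Neishtadt's iteration \cite{Ne}. One averaging step, with a loss $d$ in the radius, multiplies the size of the non-autonomous part by at most $C\ve r^2/d$. Taking $d=2C\ve r^2$, we can halve that part at least $c\Om/r$ times with a total loss of less than $r$. This gives the remainder. The coordinates and the autonomous part change by $O(\ve^9)$.

For $\nu_j=M_j+O(\delta)$, formula \eqref{V} gives
\begin{equation}\label{pre}
x'=F(x)+\ve^2y^2h(y)+O(\ve^2|x|+\ve^2\delta),
\end{equation}
where $F=x^2+O(\delta)$ and $y^2h(y)=\frac12M_1^2w_3w_4\cos^2\phi_2$. The function $h$ is holomorphic at $0$. Since $y'=y^2+O(\delta)$, replacing $x$ by $x-\ve^2\int_0^yh$ removes the second term of \eqref{pre} and preserves the form of the error. We treat $y$ in the same way.

Next, by the implicit function theorem, a translation of size $O(\delta)$ removes the term linear in $x$ from $x'$ and the term linear in $y$ from $y'$. Scalings by $1+O(\delta)$ make the coefficients of $x^2$ in $x'$ and of $y^2$ in $y'$ equal to one. These normalizations are defined for all $|\nu_j-M_j|\le r^2$. The resulting constant terms are $\lambda_j=\frac14(\nu_j^2-M_j^2)+O(\delta)$, so they can serve as parameters. Cauchy's estimates now give \eqref{nf}.
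\end{proof}

For $N=4$ all these steps commute with the exchange. The coefficients of \eqref{nf} have bounded derivatives in $\lambda_1,\lambda_2$.

\begin{lemma}\label{gamma}
Let $N=4$ and $|\lambda_j|\le\ve^7$. Then $\gamma_j=\frac3{32}\ve^4+O(\ve^5)$ and $\kappa_1-\kappa_2=O(\ve^7)$.
\end{lemma}

The proof is in Section~\ref{s72}.

\section{Explicit computation of the return map}\label{s5}

We use the sections $\Sigma_1^\pm=\{x=\pm r\}$ and $\Sigma_2^\pm=\{y=\pm r\}$. A point of a section is described by $\vp$ and by the remaining planar coordinate, which we call $z$. The return map is $\mathcal N\circ\mathcal M$, where
\[
\mathcal M:\ \Sigma_1^+\to\Sigma_1^-\to\Sigma_2^+\to\Sigma_2^-,\qquad
\mathcal N:\ \Sigma_2^-\to\Sigma_1^+ .
\]
The map $\mathcal M$ consists of a slip of the first pair, a passage through $U$, and a slip of the second pair. The map $\mathcal N$ is the passage near the saddle.

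\subsection{The slips}

\begin{proposition}\label{slip}
Let $r$ be small. For $|z|\le\ve/2$ and $|\lambda_i|\le\ve^2\delta/2$, the slip of pair $j$ induces a map $\Sigma_j^+\to\Sigma_j^-$ of the form
\begin{equation}\label{slipmap}
\hat z=S_j+\Re(H_je^{i\vp})+\OO(\mu_0^{9/8}),\qquad
\hat\vp=\vp+\Om T_j+\OO(\mu_0).
\end{equation}
Here $S_j$, $T_j$ and $H_j/\mu_0$ are uniformly bounded holomorphic functions of $(z,\lambda_1,\lambda_2)$, and the following hold.
\begin{itemize}
\item[(a)] $S_j=z+k_j\ve^2+O(\ve^2\delta)$ for $z=O(\ve^2)$.
\item[(b)] If $j=2$ or $N=4$, then
\[
H_j=\ve^{1/(2M)}\mu_0\exp(i\Om/r+b_j),
\]
where $b_j$ is uniformly bounded. If $j=1$ and $N\ge5$, we may take $H_1=0$.
\end{itemize}
All these functions, including $b_j$, are continuous in $\Om$ as long as the number of averaging steps is fixed.
\end{proposition}

The proof is in Section~\ref{s73}.

\subsection{The averaged loop}
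The \emph{averaged system} consists of the flow \eqref{nf} and the maps $S_1,S_2$. We study it along the curve
\[
\lambda_1=-s^2\sigma^2,\qquad \lambda_2=-n^2s^2\sigma^2 .
\]
In the variables $(X,Y)=(x,y)/\sigma$ and the time $\sigma t$, the field \eqref{nf} converges to \eqref{model} on bounded complex sets. Hence it has a saddle near $\sigma(s,-ns)$ with eigenvalues $\beta$ and $-\tilde n\beta$, where $\beta/\sigma\to2s$ and $\tilde n\to n$.

\begin{proposition}\label{loop}
There are $s_0>0$ and a fixed complex neighborhood of $(s_0,0)$ such that the following holds for $(s,z)$ in it. The unstable manifold of the saddle meets $\Sigma_1^+$ at a point $y=y^+(s)$, and its stable manifold meets $\Sigma_2^-$ at a point $x=x^-(s)$. The averaged orbit that leaves $\Sigma_1^+$ at $y=y^++\sigma z$ reaches $\Sigma_2^-$ at $x=x^-+\sigma\GG(s,z)$. The holomorphic function $\GG$ converges uniformly to a limit $\GG_0$ that satisfies \eqref{trans}.
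\end{proposition}

\begin{proof}
We first connect the region $R=O(\sigma)$ to the sections. Let $\Lambda$ be a large constant. For real $x$ with $\Lambda\sigma\le|x|\le r$ and complex $y=O(\sigma)$, equation \eqref{nf} gives
\[
\frac{dy}{dx}=\frac{\gamma_2}x+O\Bigl(\frac{\sigma^2}{x^2}+\frac{\delta\sigma}{|x|}+\ve^2\delta\Bigr).
\]
Thus $y$ remains $O(\sigma)$, and
\begin{equation}\label{tail}
y(\pm r)-y(\pm\Lambda\sigma)=\bigl(\chi+O(\Lambda^{-1})+o(1)\bigr)\sigma,
\end{equation}
where $\chi=\lim\gamma_2\sigma^{-1}\ln\sigma^{-1}$. We have $\chi=0$ for $N\ge5$, and $\chi=3/8$ for $N=4$ by Lemma~\ref{gamma}. The same holds with $x$ and $y$ interchanged. Letting $\ve\to0$ and then $\Lambda\to\infty$, we obtain
\begin{equation}\label{ends}
y^+=(-ns+\chi+o(1))\sigma,\qquad x^-=(s+\chi+o(1))\sigma .
\end{equation}

\emph{The case $N\ge5$.} Here $\sigma=\ve^2$ and $\chi=0$. By \eqref{tail} and Proposition~\ref{slip}(a), each piece of the rescaled orbit converges to the corresponding piece in the model of Section~\ref{s31}. So $\GG$ converges to the function \eqref{G0}, and \eqref{trans} holds because $k_1>k_2$.

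\emph{The case $N=4$.} Write $k=k_1=k_2$, $\kappa=\kappa_1$ and $\gamma=\frac3{32}\ve^4$. After the first slip,
\[
x=-r,\qquad y=y_1=y^++\sigma z+k\ve^2+O(\ve^4).
\]
We must follow the orbit to $\Sigma_2^+$ with an error $o(\sigma)$. The field $(x^2+\kappa xy,\ y^2+\kappa xy)$ has the first integral $E=-xy/(y-x)^{1+\kappa}$, and
\[
\partial_xE=-\frac{y(y+\kappa x)}{(y-x)^{2+\kappa}},\qquad
\partial_yE=\frac{x(x+\kappa y)}{(y-x)^{2+\kappa}} .
\]
Initially $E=y_1+O(\ve^4)$. We take $u=x+y$ as the independent variable. For complex parameters we integrate along a path with $\Im u=o(\ve^2)$.

As long as $E/(k\ve^2)$ stays close to $1$, we have
\[
R\asymp|u|+\ve^2,\qquad |xy|\asymp\ve^2R,\qquad y-x=|u|+O(\ve^2),
\]
and also $(y-x)^\kappa=1+o(1)$ and $u'=(1+o(1))(x^2+y^2)$. Consequently, along the passage,
\begin{equation}\label{ints}
\int dt=\frac{1+o(1)}{k\ve^2},\quad \int(y-x)\,dt=(4+o(1))\ln\Om,\quad \int R^2|dt|=O(1),
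\end{equation}
where the constant in the first formula is valid once we know that $E/(k\ve^2)\to1$.

By Lemma~\ref{gamma}, $x'$ differs from $x^2+\kappa xy$ by
\[
\gamma y+O(\ve^7+\ve^5R+\ve^4R^2+\ve^2|x|R^2),
\]
and symmetrically for $y'$. The last error contributes $O(\ve^2|xy|R)=O(\ve^4R^2)$ to $E'$. Since $(x^3-y^3)/(y-x)^2=-(y-x)+O(\ve^2)$, we get
\[
E'=-(1+o(1))\gamma\,(y-x)+O(\ve^6+\ve^4R^2).
\]
By \eqref{ints}, the total change of $E$ is $-(\frac38+o(1))\sigma$, and every partial change is $O(\sigma)$. This is $o(\ve^2)$, which justifies the assumption on $E$.

On $\Sigma_2^+$ we have $E=-x+O(\ve^4)$. So the orbit arrives there with $x=-y_1+(\frac38+o(1))\sigma$. The second slip adds $k\ve^2+O(\ve^4)$, and \eqref{ends} gives
\[
\GG_0(s,z)=(n-1)s-z-\tfrac38 .
\]
This satisfies \eqref{trans} with $s_0=3/(8(n-1))$.
\end{proof}

By Cauchy's estimates the derivatives of $\GG$ converge too. In particular, $\GG(\cdot,0)$ has a unique zero $s_*$ near $s_0$, and this zero is real.

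\subsection{The maps $\mathcal M$ and $\mathcal N$}
From now on we use the coordinate $z=(y-y^+)/\sigma$ on $\Sigma_1^+$ and the coordinate $g=(x-x^-)/\sigma$ on $\Sigma_2^-$. We need $\mathcal N$ only for $\mu_0\le g\le\mu_0^{1/2}$.

\head{The choice of $r$.}
The derivative of the field \eqref{nf} has norm at most $C(R+\sigma)$. The orbits under consideration spend a time of at most $C\Om/\sigma$ in the region $R=O(\sigma)$. Outside that region $\int R\,dt=O(\ln\Om)$. Thus the integral of the norm of the derivative along a passage through $U$ is at most $C\Om$, with $C$ independent of $r$ when $\Om$ is large.

Apply Gronwall's inequality to the equations and to their variational equations. It shows that the remainder in Proposition~\ref{local} changes each passage map by $\OO(e^{C'\Om-c\Om/r})$, with $C'$ independent of $r$. We fix $r$ so small that this is $\OO(\mu_0^{n+5})$.

\begin{proposition}\label{M}
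The map $\mathcal M$ is given by
\[
g=\GG(s,z)+\Re\bigl(H(s,z)e^{i\vp}\bigr)+\OO(\mu_0^{9/8}),\qquad
\hat\vp=\vp+\Theta(s,z)+\OO(\mu_0),
\]
where $\Theta=\OO(1)$ and $H=\OO(\mu_0)$. There is a sequence $\Om\to\infty$ along which $\mu:=|H(s_*,0)|\ge\mu_0$.
\end{proposition}

\begin{proof}
Let $T$ be the duration of the averaged passage from $\Sigma_1^-$ to $\Sigma_2^+$. This duration and the passage map are $\OO(1)$, by Cauchy's estimates. Compose the passage with the two maps \eqref{slipmap} and use Taylor's formula. This gives the stated form, with
\begin{equation}\label{two}
\sigma H=AH_1+H_2e^{i\Om(T_1+T)} .
\end{equation}
Here $A=\OO(1)$ is the derivative of the averaged map $\Sigma_1^-\to\Sigma_2^-$, which is real and nonzero. For $N\ge5$ we have $H_1=0$, and the lower bound follows from Proposition~\ref{slip}(b).

For $N=4$ we must prevent the two terms of \eqref{two} from cancelling. Let $\Om$ range over $[\Om_0,2\Om_0]$ with $s=s_*$ and $z=0$. We use one number of averaging steps on the whole interval, which at most halves $c$; we allow for this in the choice of $r$. Both terms are then continuous and nonzero. By \eqref{ints} and Proposition~\ref{slip}(b), their ratio has a continuous argument equal to $(1+o(1))\Om^3/k_1$. For every large $\Om_0$ this argument is a multiple of $2\pi$ somewhere in the interval. At that point $\sigma|H|\ge|H_2|$.
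\end{proof}

\begin{proposition}\label{N}
Along a subsequence, for $s$ near $s_0$ and $\mu_0\le g\le\mu_0^{1/2}$, the map $\mathcal N$ is given by
\begin{align*}
z_1&=g^{\tilde n}D(s,g,g^{\tilde n})+\OO(\mu_0^{n+5}),\\
\vp_1&=\hat\vp-\frac\Om\beta\ln g+\Theta_1(s,g,g^{\tilde n})+\OO(\mu_0^{n+5}).
\end{align*}
The functions $D$, $1/D$ and $\Theta_1$ are $\OO(1)$ as functions of their three arguments.
\end{proposition}

\begin{proof}
We use finitely smooth linearization \cite{IY}. If a smooth family of planar fields passes through a field with a nonresonant saddle, then near that saddle and that parameter it is $C^6$ conjugate to a linear family, jointly in the parameters. The saddle of \eqref{model} is nonresonant because $n$ is irrational. A rapidly convergent subsequence of our rescaled fields can be interpolated by one smooth family with an additional parameter. So we have uniformly bounded linearizing coordinates $(u,v)$, in which
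\[
u'=\beta u,\qquad v'=-\tilde n\beta v\qquad\text{on }[0,1]^2 .
\]

The transitions from $\Sigma_2^-$ to $\{v=1\}$ and from $\{u=1\}$ to $\Sigma_1^+$ converge in $C^5$ to local diffeomorphisms, by \eqref{tail} and Cauchy's estimates. Their durations are $\OO(1)$. They have the forms $u=gD_1(s,g)$ and $z_1=vD_2(s,v)$, with $D_1>0$ and $|D_2|$ bounded away from zero. The linear flow takes $(u,1)$ to $(1,u^{\tilde n})$ in time $-\beta^{-1}\ln u$. Composing the three maps gives the result.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s6}

\subsection{The rank one limit}
Let $\Om$ run through the sequence of Propositions~\ref{M} and~\ref{N}. Put
\[
\rho=\frac{\Om\mu}{L\beta(s_*)} .
\]
Then $\mu/\rho\to0$ and $\mu_0\le\mu\le\rho\le\ve^{-C}\mu_0$. Let $a_0\in[0,2\pi)$ be a constant, to be chosen below. We introduce a parameter $a$ and coordinates $(\mathsf X,\theta)$ by
\begin{gather*}
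\GG(s,0)=\rho-\frac{\mu(a+a_0)}L,\qquad z=-\frac{\mu\mathsf X}{\partial_z\GG(s_*,0)},\\
\theta=\vp+\mathrm{const},\qquad \Re\bigl(H(s_*,0)e^{i\vp}\bigr)=-\mu\sin\theta .
\end{gather*}
We take $a\in[0,2\pi]$ and $|\mathsf X|\le2$.

By \eqref{trans}, both $s-s_*$ and $z$ are $\OO(\mu_0)$ as functions of the new variables. Any function of $(s,z)$ that is $\OO(1)$ is therefore constant up to $\OO(\mu_0)$. Proposition~\ref{M} gives
\[
g=\rho-\mu w,\qquad w=\frac{a+a_0}L+\mathsf X+\sin\theta+\OO(\mu_0^{1/8}),
\]
and $\hat\vp=\theta+\mathrm{const}+\OO(\mu_0)$. In particular $g=\rho(1+o(1))$, so Proposition~\ref{N} applies.

Since $|\ln g|=O(\Om)$, replacing $\beta$ by $\beta(s_*)$ in the logarithmic term costs $\OO(\mu_0)$. Moreover,
\[
-\frac{\Om}{\beta(s_*)}\ln g=\mathrm{const}-\frac{L\rho}\mu\ln\Bigl(1-\frac\mu\rho w\Bigr)=\mathrm{const}+Lw+o(1)
\]
in $C^3$. We choose $a_0$ to cancel the sum of the constants modulo $2\pi$. The return map $F_a=\mathcal N\circ\mathcal M$ becomes
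\[
\mathsf X_1=\OO(\mu_0^{(n-1)/2}),\qquad \theta_1=\theta+a+L(\mathsf X+\sin\theta)+o(1),
\]
where the last error is measured in $C^3$. It is an embedding because it is induced by a flow. This proves (R1).

The Jacobian of $(\mathsf X,\theta)\mapsto(w,\hat\vp)$ tends to $1$. The Jacobian of $\mathcal N$ is $\tilde ng^{\tilde n-1}D\,(1+o(1))$. For fixed $a$, both $g$ and $D$ are constant up to factors $1+o(1)$. This proves (R2). It also shows that
\begin{equation}\label{inv}
|\det DF_a|<1,\qquad \|(DF_a)^{-1}\|\le e^{C\Om}.
\end{equation}

\subsection{From four clusters to $N$ oscillators}\label{s62}
Let $\omega(a)\in\RR^N$ be a smooth curve of frequencies corresponding to $F_a$. We now consider the full system with frequencies $\omega(a)+v$, where $v\in\RR^N$ is small and $\Om$ is fixed.

For $N\ge5$ we extend the section by the $N-4$ phase differences inside the third cluster. At $v=0$ each of them obeys the linearized equation
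\[
\dot\xi=-\bigl(w_3+w_4\cos\phi_2+w_1\cos(\theta_1-\theta_3)+w_2\cos(\theta_2-\theta_3)\bigr)\xi .
\]
A return takes a time $T_*\ge c\,\Om/\sigma=c\,\Om^3$. Integration by parts shows that the last two terms have integral $O(\ve+\ve T_*)$. Outside the two slips, which have bounded duration, $|\cos\phi_2|\le\frac12$. Since $w_3\ge1$ and $w_4=\frac12$, the normal derivative of the return map is at most $e^{-c'\Om^3}$. By \eqref{inv}, its product with $\|(DF_a)^{-1}\|^4$ tends to zero.

The invariant annulus is therefore normally contracting to order four, and it persists by the graph transform \cite{HPS}. To handle its boundary, cut off the normal component of the map near $|\mathsf X|=2$ and extend the image graphs by zero. We treat $a$ as an additional base variable. For small $v$ we obtain a forward invariant graph over $\Sigma$, which tends to zero in $C^3$ as $v\to0$, jointly in $a$. A neighborhood of this graph is foliated by strong stable leaves, and this foliation is absolutely continuous \cite{BP}.

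Let $F_{a,v}:\Sigma\to\Sigma$ be the return map on the graph. For $N=4$ there are no normal directions, and $F_{a,v}$ is the return map itself.

\subsection{The measure of the parameter set}
For each $\Om$ in our sequence choose a ball $B_\Om\subset\RR^N$ around $0$. We take it so small that, for $v\in B_\Om$, the family $F_{a,v}$ is $\Om^{-1}$-close to $F_a$ in $C^3$ and their Jacobians agree within a factor of $2$. Every choice of points $v_\Om\in B_\Om$ then gives a sequence of families satisfying (R1) and (R2).

Call $(a,v)$ \emph{good} if $F_{a,v}$ has an ergodic SRB measure for which almost every point of $\Sigma$ is generic. For every large $\Om$ and \emph{every} $v\in B_\Om$, the good values of $a$ contain a set of positive measure. Otherwise we could select a sequence $v_\Om$ that contradicts Proposition~\ref{WY}. Fix such an $\Om$.

The good pairs form a Borel set. Indeed, convergence of almost all empirical measures to a single limit is a Borel condition, and the limit is a Borel function of $(a,v)$. Ergodicity is a Borel condition on the limit. So is the SRB property, which says that the entropy is positive and equals the largest exponent \cite{LY}. By Fubini's theorem there is a value of $a$ for which the good $v$ have positive measure. Let $\Delta$ be the corresponding set of vectors $\omega(a)+v$.

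For these frequencies the return map has a trapping region, and its attractor lies in the invariant graph. The SRB measure has one positive exponent. Its second exponent in the graph is negative because the Jacobian is less than one, and its normal exponents are negative. So it is an SRB measure of the full return map. By absolute continuity of the strong stable foliation, almost every point near the attractor is generic for it. The return time is smooth and bounded, so suspension gives both statements of Theorem~\ref{main}. \qed

\section{Computational proofs}\label{s7}

\subsection{Proof of Lemma \ref{avg}}\label{s71}
Put $u_j=e^{i\theta_j}$ for $j=1,2$ and $v_k=e^{i\theta_k}$ for $k=3,4$. For $l\in\mathbb Z$ put $A_l=\sum_jw_ju_j^l$ and $B_l=\sum_kw_kv_k^l$. Let $\hat\omega_i$ be $\omega_i$ minus the weighted mean frequency of its pair. Modulo the common rotation, the vector field \eqref{four} is $\Om\partial_\vp+D+\frac12(P+Q)$, where, as derivations,
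\begin{align*}
Du_j&=i\hat\omega_ju_j+\tfrac12(A_1-A_{-1}u_j^2),&Pu_j&=B_1,&Qu_j&=-B_{-1}u_j^2,\\
Dv_k&=i\hat\omega_kv_k+\tfrac12(B_1-B_{-1}v_k^2),&Pv_k&=-A_{-1}v_k^2,&Qv_k&=A_1 .
\end{align*}
The fields $P$ and $Q$ are complex conjugates. We have $[\partial_\vp,P]=iP$, $[\partial_\vp,D]=0$, $D\vp=0$ and $D\phi_j=\nu_j-M_j\sin\phi_j$.

We remove the dependence on $\vp$ order by order, using Lie transforms whose generators have zero mean. The first generator is $\ve W$, with $W=-\frac i2(P-Q)$. Writing $Y=\frac12(P+Q)$, it turns the field into
\begin{multline*}
\Om\partial_\vp+D+\ve\bigl([W,D]+\tfrac12[W,Y]\bigr)\\
+\ve^2\bigl(\tfrac12[W,[W,D]]+\tfrac13[W,[W,Y]]\bigr)+O(\ve^3).
\end{multline*}
The later generators do not change the mean through order $\ve^2$. So the normal form is
\begin{equation}\label{lie}
\Om\partial_\vp+D-\frac{i\ve}4[P,Q]+\frac{\ve^2}4\Re[P,[Q,D]]+O(\ve^3),
\end{equation}
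and we continue until it is independent of $\vp$ up to $O(\ve^9)$.

Write $\equiv$ for equality modulo terms that do not involve $v_3,v_4$. Then $[P,Q]u_j\equiv-2|B_1|^2u_j$. This is a common rotation of the first pair, and it does not affect $\phi_1$. For $G=[Q,D]$ we find
\begin{align*}
Gu_j&=\bigl((i\hat\omega_j-\tfrac12M_1)B_{-1}+DB_{-1}\bigr)u_j^2+A_1B_{-1}u_j-\tfrac12A_2B_{-1},\\
Gv_k&=A_1\bigl(i\hat\omega_k+\tfrac12M_2-B_{-1}v_k+\tfrac12B_{-2}v_k^2\bigr)-DA_1 .
\end{align*}
Put $J=|B_1|^2-\frac12|B_2|^2$. Then $GB_1\equiv-JA_1$ and $P(DB_{-1})\equiv-JA_{-1}$. It follows that
\begin{align*}
[P,G]u_j&=P(Gu_j)-GB_1\\
&\equiv2i\hat\omega_j|B_1|^2u_j+2B_1(DB_{-1})u_j+J(A_1-A_{-1}u_j^2).
\end{align*}
Divide by $iu_j$ and subtract the results for $j=1$ and $j=2$. This gives
\[
[P,G]\phi_1\equiv2|B_1|^2(\nu_1-M_1\sin\phi_1)+|B_2|^2M_1\sin\phi_1 .
\]
Now $|B_2|^2=(w_3-w_4)^2+4w_3w_4\cos^2\phi_2$, and the $\vp$-component of \eqref{lie} is $\Om(1+O(\ve^2))$. Dividing by $\ve$ times this component gives \eqref{V} with an error $O(\ve^3)$. The computation is valid for arbitrary weights, so it gives $V_2$ as well.

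For $N=4$ the construction respects both symmetries of \eqref{sym}. The first of them makes the expansion of $V_j$ even in $\ve$. This gives the improved errors with $\delta=\ve^2$.

Finally, the Lie transforms replace $\vp$ by an angle $\tilde\vp=\vp+O(\ve)$. To restore $\vp$, move the new planar coordinates along the flow of $(V_1,V_2)$ for the time $\ve(\vp-\tilde\vp)$. This changes them by $O(\ve^2)$ and gives the same averaged equations, with time $\ve\vp$. \qed

\subsection{Proof of Lemma \ref{gamma}}\label{s72}
The statement about $\kappa_j$ follows from the exchange symmetry. It suffices to compute $\gamma=\gamma_1=\gamma_2$ for one value $\lambda_1=\lambda_2=O(\ve^7)$.

When $\lambda_1=\lambda_2$, the diagonal $x=y$ is invariant under \eqref{nf}. For some $\lambda_1=\lambda_2=O(\ve^8)$ the restriction to the diagonal has a double zero $x=O(\ve^4)$. The eigenvalues there are $0$ along the diagonal and $-2\gamma+O(\ve^6)$ across it.

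In the original variables this equilibrium is a closed orbit of \eqref{sym} in the torus $q=0$, up to an exponentially small $C^1$ change of the equations. That change affects none of the estimates below. On this orbit $\nu:=\nu_1=1+O(\ve^2)$ and $c:=\cos p=O(\ve)$. Let $\langle\cdot\rangle$ denote the average over the orbit in the original time.

The exponent within the torus is the average divergence, so
\begin{equation}\label{div}
\langle c\rangle+\langle\cos\vp\rangle+2\langle c\cos\vp\rangle=0 .
\end{equation}
The transverse exponent is $-\langle c+\cos\vp\rangle$. Hence $\gamma=-\langle c\cos\vp\rangle+O(\ve^5)$. The derivative of $\ln\sin p$ has zero average, which gives
\begin{equation}\label{id}
\langle c\cos\vp\rangle=\Bigl\langle c\Bigl(\frac\nu{\sin p}-1\Bigr)\Bigr\rangle
=(\nu-1)\langle c\rangle+\tfrac12\langle c^3\rangle+O(\ve^5).
\end{equation}

Put $h=\ve\sin\vp$. Time averages are averages in $\vp$ with the weight $(1-h(1+c))^{-1}=1+h+O(\ve^2)$. By \eqref{sym}, $dc/d\vp=\ve(1+h)\cos\vp+O(\ve^3)$. So, for a constant $c_0$,
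\[
c=c_0+h+\tfrac12h^2+O(\ve^3),\qquad \langle c\rangle=c_0+\tfrac34\ve^2+O(\ve^3).
\]
The weight is thus a function of $\sin\vp$ up to $O(\ve^4)$, and therefore $\langle\cos\vp\rangle=O(\ve^4)$. The right side of \eqref{id} is $O(\ve^3)$. So \eqref{div} gives $\langle c\rangle=O(\ve^3)$, that is, $c_0=-\frac34\ve^2+O(\ve^3)$. Then
\begin{align*}
\langle c^3\rangle&=\frac1{2\pi}\int_0^{2\pi}\bigl(h^4+3h^2(c_0+\tfrac12h^2)\bigr)d\vp+O(\ve^5)\\
&=\bigl(\tfrac38-\tfrac98+\tfrac9{16}\bigr)\ve^4+O(\ve^5)=-\tfrac3{16}\ve^4+O(\ve^5).
\end{align*}
Substituting into \eqref{id} gives $\gamma=\frac3{32}\ve^4+O(\ve^5)$. \qed

\subsection{Proof of Proposition \ref{slip}}\label{s73}
We treat $j=2$ first. Near $\Sigma_2^\pm$ we use flow-box coordinates $(\tau,z)$ for \eqref{nf}: the point $(\tau,z)$ is the image of $(x,y)=(z,\pm r)$ under the flow of complex time $\tau$.

Start the true solution at $(\tau,z,\vp)$ near $\Sigma_2^+$, and follow it for $0\le t\le2/r$. Let $(\hat\tau,\hat z)$ be its final position near $\Sigma_2^-$, and put
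\[
\TT(\tau,z,\vp)=(\hat\tau-\tau,\ \hat z).
\]

\head{Step 1. Extension to complex time.}
We claim that, for a large constant $\ell$, the function $\TT$ is holomorphic and bounded for
\begin{equation}\label{dom}
|\Re\tau|\le1,\quad -\tfrac1{2M}\le\Im\tau\le\tfrac1M-\ell\ve,\quad |z|\le\ve,\quad |\Im\vp|\le1 ,
\end{equation}
and $|\lambda_i|\le\ve^2\delta$.

We work in the original, unaveraged variables. Put $u=\phi_1-\pi/2$, and define $\xi$ and $\zeta$ by
\[
M\tan\bigl(\tfrac12\phi_2-\tfrac\pi4\bigr)=-\frac1\xi,\qquad \zeta=e^{i\phi_2}=i\,\frac{M\xi-i}{M\xi+i}.
\]
The uncoupled slip is $\xi_0(t)=-1/r+\tau+t$, and $\zeta$ vanishes at $\xi=i/M$. Let
\[
\alpha=\frac{w_3}M=1-\frac1{2M}\in[\tfrac12,1),\qquad d=\Bigl|\xi-\frac iM\Bigr| .
\]
Relative to the weighted mean phase of the second pair, $e^{i\theta_3}$ and $e^{i\theta_4}$ equal $\zeta^{1-\alpha}$ and $\zeta^{-\alpha}$. Also $d\xi/d\phi_2=(1+M^2\xi^2)/(2M)$. Hence \eqref{four} takes the form
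\[
\xi'=\frac{1+O(\ve)+\mathsf a}{1+\ve\mathsf c},\qquad
u'=\frac{O(\ve+|u|^2)+\mathsf b}{1+\ve\mathsf c}.
\]
The functions $\mathsf a,\mathsf b,\mathsf c$ of $(\xi,u,\vp)$ contain only the harmonics $e^{\pm i\vp}$, and they satisfy
\[
\mathsf a=O(d^{1-\alpha}),\qquad \mathsf b,\ \mathsf c=O(d^{-\alpha}).
\]
A derivative in $u$ preserves these bounds, and a derivative in $\xi$ costs a factor $d^{-1}$. Explicitly,
\begin{equation}\label{b}
\mathsf b=-\sin\tfrac{\phi_1}2\Bigl[(w_3\zeta^{1-\alpha}+w_4\zeta^{-\alpha})e^{i\vp}+(w_3\zeta^{\alpha-1}+w_4\zeta^{\alpha})e^{-i\vp}\Bigr].
\end{equation}

Let $\mathsf A$ and $\mathsf B$ be the primitives of $\mathsf a$ and $\mathsf b$ in $\vp$ with zero mean. Put $\tilde\xi=\xi-\ve\mathsf A$ and $\tilde u=u-\ve\mathsf B$. For $d\ge\ve$ and $|u|\le1$, the chain rule gives
\begin{equation}\label{tilde}
\tilde\xi'=1+O(\ve d^{-\alpha}),\qquad
\tilde u'=-\ve\,\partial_\xi\mathsf B+O(|u|^2+\ve d^{-2\alpha}).
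\end{equation}

Initially $\xi-\xi_0$ and $u$ are $O(\ve)$. As long as $|\xi-\xi_0|\le\ell\ve/2$, we have $d\ge\frac12|\xi_0-i/M|\ge\ell\ve/2$. Therefore
\[
\int d^{-\alpha}dt\le C,\quad \int\ve d^{-1-\alpha}dt\le C\ve^{1-\alpha},\quad
\int\ve d^{-2\alpha}dt\le C\ve^{2-2\alpha}\ln\Om,
\]
with $C$ independent of $\ell\ge2$. So \eqref{tilde} gives
\[
|\xi-\xi_0|\le C_0\ve,\qquad u=O(\ve^{1-\alpha}),
\]
with $C_0$ independent of $\ell$. If $\ell>2C_0$, these bounds persist on the whole interval. This proves the claim. We now increase $\ell$ by one and shrink the other ranges slightly, so that the derivatives of $\TT$ are $O(\ve^{-C})$.

\head{Step 2. The first harmonic near the singularity.}
Take $\tau=\tau_1=i(1/M-\ell\ve)$. The closest approach occurs at $t_0=1/r$. Define $\eta$ by $\xi(t_0)-\xi_0(t_0)=\ve\eta$, so that $|\eta|\le C_0$.

Up to $o(1)$, the number $\eta$ does not depend on the initial phase $\vp$. To see this, fix $\iota>0$. On $[0,t_0-\iota]$ the orbit stays in a bounded set, where Lemma~\ref{avg} applies. There $\tilde\xi$ agrees with the averaged coordinate up to $O(\ve^2)$, so it is independent of the initial phase to that accuracy. By \eqref{tilde}, the interval $[t_0-\iota,t_0]$ contributes $O(\iota^{1-\alpha})$ to $\eta$. Moreover $\xi(t_0)-\tilde\xi(t_0)=o(\ve)$. Letting $\ve\to0$ and then $\iota\to0$ proves the assertion. Let $\eta_0$ be the value of $\eta$ for $\vp=0$.

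At the final time, \eqref{tilde} gives
\[
\hat z=\tfrac12\tilde u+o(\ve^{1-\alpha})=-\frac\ve2\int_0^{2/r}\partial_\xi\mathsf B\,dt+o(\ve^{1-\alpha}).
\]
Substitute $t=t_0+\ve v$. The phase is then $\vp+\Om/r+v$. For bounded $v$ we have
\[
\xi-i/M=\ve(v-v_0+o(1)),\qquad v_0=i\ell-\eta_0,\qquad \Im v_0>0 .
\]
After the factor $\ve^{1-\alpha}$ is extracted, the integrand is dominated by $C(1+|v|)^{-1-\alpha}$.

By \eqref{b}, the harmonic $e^{i\vp}$ contributes a nonzero constant times
\[
\int_\RR(v-v_0)^{-1-\alpha}e^{iv}\,dv=C_\alpha e^{iv_0},\qquad |C_\alpha|=\frac{2\pi}{\Gamma(1+\alpha)},
\]
by Hankel's formula. The harmonic $e^{-i\vp}$ is of lower order if $\alpha>\frac12$. If $\alpha=\frac12$, its leading integral vanishes, because the contour can be closed in the lower half-plane. Thus, for a constant $C_*\ne0$,
\begin{equation}\label{top}
\hat z=\ve^{1-\alpha}\bigl(C_*e^{-\ell-i\eta_0}e^{i(\vp+\Om/r)}+o(1)\bigr),
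\end{equation}
uniformly in $z$, $\lambda_1$, $\lambda_2$ and real $\vp$.

\head{Step 3. Return to real time.}
The time-$2/r$ map commutes with the flow. In both flow boxes the true field is $\partial_\tau+\Om\partial_\vp+O(e^{-c\Om/r})$. Hence
\[
(\partial_\tau+\Om\partial_\vp)\TT=O(\ve^{-C}e^{-c\Om/r})=O(\mu_0^2)
\]
when $r$ is small. Write $\TT=\sum_k\TT_k(\tau)e^{ik\vp}$. By analyticity in $\vp$,
\[
\partial_\tau\TT_k+ik\Om\TT_k=O(e^{-|k|/2}\mu_0^2).
\]
For $k\ge1$ we multiply by $e^{ik\Om\tau}$ and integrate along the segment from $0$ to $\tau_1$. On this segment the multiplier has modulus at most one. This gives
\begin{equation}\label{down}
\TT_k(0)=(e^\ell\mu_0)^k\,\TT_k(\tau_1)+O(e^{-k/2}\mu_0^2).
\end{equation}
The negative harmonics follow by complex conjugation. So at $\tau=0$ the harmonics $k=\pm1$ are $\OO(\mu_0)$, and the sum of those with $|k|\ge2$ is $\OO(\mu_0^2)$.

The orbit meets $\Sigma_2^-$ at time $2/r-\hat\tau$ with coordinate $\hat z$, up to errors $\OO(\mu_0^2)$. This proves \eqref{slipmap}. Here $S_2$ is the second component of $\TT_0(0)$, and $H_2$ is twice the second component of $\TT_1(0)$. The constant shift of $\vp$ caused by the slip is included in $\Om T_2$.

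Formulas \eqref{top} and \eqref{down} give (b), with $b_2=\ln(2C_*)-i\eta_0+o(1)$. The last term is the principal logarithm of a factor close to one, so $b_2$ is continuous.

For $N=4$ the case $j=1$ follows by the exchange symmetry. For $N\ge5$, the uncoupled slip of the first pair has its singularities at height $1/M_1=1$. By Lemma~\ref{avg}, the corresponding function $\TT$ is holomorphic and bounded on a neighborhood of $|\Im\tau|\le\frac34$. Step 3 then bounds its nonconstant part by $\OO(e^{-3\Om/4}+\mu_0^2)$. This is $\OO(\mu_0^{9/8})$ because $M\ge\frac32$.

\head{Step 4. The mean.}
Up to $O(\ve^9)$, the function $S_2$ is the transition map of the averaged field of Lemma~\ref{avg}. Equation \eqref{pre} holds along the whole slip. If $z=O(\ve^2)$, then $x$ stays within $O(\ve^2)$ of the origin chosen in Proposition~\ref{local}. At that origin $x=O(\delta)$, $F=O(\ve^2\delta)$ and $F'=O(\ve^2)$. Hence along the slip
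\[
x'=\ve^2y^2h(y)+O(\ve^2\delta),\qquad dt=(1+O(\delta))\,dy/y^2 .
\]
So $x$ increases by $\ve^2\int_{|y|>r}h+O(\ve^2\delta)$. The substitution made after \eqref{pre} adds $\ve^2\int_{|y|<r}h$. Finally,
\[
\int_\RR h(y)\,dy=\frac{M_1^2w_3w_4}{2M_2}\int_0^{2\pi}\frac{\cos^2\phi}{1-\sin\phi}\,d\phi=k_2 .
\]
The same computation with the pairs interchanged gives $k_1$. This proves (a). \qed

\end{document}
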